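\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Knotting the skeleton of a cotangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nearby Lagrangian conjecture fails for regular Lagrangians and for images of the zero section under symplectomorphisms. In every sufficiently large dimension there is a closed simply-connected manifold $M$ and a Weinstein homotopy of $T^*M$, with fixed symplectic form and Morse function, that changes the skeleton from the zero section to a smooth Lagrangian not Hamiltonian isotopic to it. This Lagrangian is flexible and formally isotopic to the zero section, which answers two questions of Eliashberg, Ganatra and Lazarev. As an application, we show that Legendrians with isotopic Weinstein thickenings need not be Legendrian isotopic, which solves a problem of Eliashberg.
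\end{abstract}

\maketitle

\section{Introduction}

A Weinstein manifold retracts along its Liouville flow onto an isotropic subset, its skeleton. The basic example is the cotangent bundle of a closed manifold $M$, whose skeleton is the zero section. A Weinstein homotopy preserves the symplectic manifold, but it need not move the skeleton by an isotopy, since a smooth skeleton can become singular and later become smooth again. In this paper we study whether the isotopy class of a smooth skeleton survives this process.

The question is a special case of Arnold's nearby Lagrangian conjecture, which predicted that every closed exact Lagrangian $L\subset T^*M$ is Hamiltonian isotopic to the zero section. The conjecture holds for $M=S^2$ and $M=T^2$ \cite{Hind,DGI}, and in general the projection $L\to M$ is a simple homotopy equivalence \cite{Ab,Kr,AK}. Abouzaid, Courte, Guillermou and Kragh \cite{ACGK} related the problem to Waldhausen's space of tubes. \'Alvarez-Gavela, Igusa and Sullivan \cite{AIS} used this space to construct Legendrians in $1$-jet spaces with non-trivial tube torsion. Recently OpenAI \cite{OAI} disproved the conjecture for $M=S^9\times S^{N-1}$ and some large even $N$, using a class in the ninth homotopy group of the tube space.

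Three more restrictive uniqueness statements had been proposed before that counterexample. Each imposes a hypothesis on the way the Lagrangian sits in the ambient Weinstein manifold, and none is decided in \cite{OAI}.
\begin{itemize}
\item Eliashberg, Ganatra and Lazarev asked whether all closed \emph{regular} Lagrangians in $T^*M$ are Hamiltonian isotopic \cite[Problem 3.5(i)]{EGL}. A Lagrangian is regular if a Weinstein homotopy makes the Liouville field tangent to it.
\item They proved that \emph{flexible} Lagrangians satisfy a uniqueness h-principle up to symplectomorphism. They asked whether formally isotopic flexible Lagrangians are in fact Hamiltonian isotopic \cite[Remark 4.3(iii)]{EGL}.
\item Eliashberg asked whether a Legendrian is determined up to isotopy by the isotopy class of its \emph{Weinstein thickening} \cite[Problem 2.2]{El}. He observed that this would follow from the nearby Lagrangian conjecture for images of the zero section under global symplectomorphisms.
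\end{itemize}
We will show that all three questions have negative answers.

\subsection{Regular and flexible Lagrangians}

By a \emph{standard} Weinstein structure on $T^*M$ we mean one of the usual Morse perturbations of the canonical structure. Its symplectic form is the canonical one and its skeleton is the zero section, which we also denote by $M$. See Section \ref{sec:background} for this and the other definitions. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an integer $n_0$ with the following property. Let $M$ be the connected sum of a closed connected manifold of dimension $n\ge n_0$ with $m\ge1$ copies of $S^9\times S^{n-9}$. Then there are closed exact Lagrangians $L_0=M, L_1,\dots,L_m$ in $T^*M$ such that:
\begin{enumerate}
\item For each $i$ there are a standard Weinstein structure $(\lambda_0,\phi)$ and a symplectomorphism $\Phi$ of $T^*M$ with $\Phi(M)=L_i$ and $\Phi_*\lambda_0=\lambda_0-dk$, where $k$ has compact support and
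\[
(\lambda_0-r\,dk,\ \phi),\qquad r\in[0,1],
\]
is a Weinstein homotopy. The skeleton at $r=1$ is $L_i$, and $L_i$ is regular and flexible.
\item Each $L_i$ is formally Lagrangian isotopic to the zero section.
\item For $i\ne j$, the Legendrian lifts of $L_i$ and $L_j$ to $J^1M$ are not Legendrian isotopic. In particular, $L_i$ and $L_j$ are not Hamiltonian isotopic.
\end{enumerate}
\end{theorem}

The isotopies in (3) are isotopies of unparametrized submanifolds. The homotopy in (1) creates no critical points and is constant near the existing ones.

\begin{example}
Take $M=S^9\times S^{n-9}$ and $m=1$. Then $M$ is simply-connected and $L_1$ is a regular Lagrangian that is not Hamiltonian isotopic to the zero section. This answers the first question. The Lagrangians $L_0$ and $L_1$ are flexible and formally isotopic, which answers the second. They also disprove the special case of the nearby Lagrangian conjecture singled out by Eliashberg.
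\end{example}

The symplectomorphism $\Phi$ preserves the Liouville form outside a compact set, but it is not the identity there. In general this cannot be avoided.

\begin{example}
The proof of Theorem \ref{thm:main} applies without change to the Lagrangians $L_i\times S^1\subset T^*P$, where $P=M\times S^1$. Let $\vartheta$ be the angular form of $S^1$, and let $\Psi$ be any compactly supported exact symplectomorphism of $T^*P$. Apply $\Psi$ to the graph of $c\vartheta$ and then translate by $-c\vartheta$. As $c$ increases from $0$ to a large number, this is an exact Lagrangian isotopy from $\Psi(P)$ to $P$. So $L_1\times S^1$ is not of the form $\Psi(P)$.
\end{example}

\subsection{Weinstein thickenings of Legendrians}

A closed Legendrian $\Lambda$ has a neighborhood modeled on $J^1\Lambda$, and a small disk bundle in $T^*\Lambda\times\{0\}$ is a Weinstein hypersurface $\Sigma(\Lambda)$, called its thickening. It is through this hypersurface that $\Lambda$ enters the theory of Weinstein pairs and stops. A Legendrian isotopy induces an isotopy of thickenings. The next result shows that the converse is false.

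\begin{theorem}\label{thm:thickening}
Let $\Lambda_0,\dots,\Lambda_m\subset J^1M$ be Legendrian lifts of the Lagrangians constructed in Theorem \ref{thm:main}. They are formally Legendrian isotopic, and their thickenings $\Sigma(\Lambda_i)$ are isotopic through Weinstein hypersurfaces. No two of them are Legendrian isotopic.
\end{theorem}

So one isotopy class of Weinstein hypersurfaces can contain the thickenings of arbitrarily many distinct Legendrians. A related result is due to Courte \cite{Co}, who found non-diffeomorphic Legendrians with Hamiltonian isotopic symplectizations. His examples rely on Whitehead torsion, whereas ours can be simply-connected.

\subsection{Loops of Legendrians}

Both theorems rest on a general way of changing a skeleton. Let $\overline V$ be a compact $(n-1)$-manifold, possibly with boundary, and let $V$ be its interior. A \emph{collar} in a closed $n$-manifold $M$ is an embedding $[-1,4]\times\overline V\subset M$. Let $f$ be a compactly supported loop of Legendrian embeddings $V\to J^1V$, based at the zero section. Running through the loop along the collar gives a closed Legendrian $\Lambda(f)\subset J^1M$; see Section \ref{ssec:families}.

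\begin{theorem}\label{thm:loops}
For every collar and every such loop $f$, there are a standard Weinstein structure and a symplectomorphism $\Phi$ of $T^*M$ such that $L=\Phi(M)$ has all the properties in Theorem \ref{thm:main}(1). The Lagrangian $L$ agrees with the zero section over the complement of the collar, and its Legendrian lift is Legendrian isotopic to $\Lambda(f)$. If $f$ is formally trivial, then $L$ is formally Lagrangian isotopic to the zero section.
\end{theorem}

We now sketch the proofs. For a suitable standard Weinstein structure, the part of $T^*M$ over the collar is a long piece of the symplectization of $J^1V$. We extend $f$ to a contact isotopy and perform it slowly along this piece. Since $f$ is a loop, the final contactomorphism can be taken to be supported away from the skeleton. The Liouville flow then carries its support to infinity, and we obtain a global symplectomorphism. Since the isotopy is slow, the old Morse function remains a Lyapunov function. We apply this to a loop built from a family of tubes as in \cite{OAI}. We take the class of the family to be divisible by two, and this forces the loop to be formally trivial.

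Several ingredients come from earlier work. The family of tubes, the Legendrians that it generates and the homotopy-theoretic obstruction, Theorem \ref{thm:one_critical}, are those of \cite{OAI}. Turning a Legendrian isotopy into a Lagrangian cylinder or into the holonomy of a Liouville form is standard \cite{EG,Cha,CE}. Legendrian loops were studied by K\'alm\'an \cite{Ka} and were used by Casals and Gao \cite{CG} to produce distinct Lagrangian fillings. Proposition \ref{prop:transport} adapts Chekanov's lifting theorem \cite{Che} to the behavior at infinity that we need.

Our construction leaves the following question open.

\begin{question}
Is every closed exact Lagrangian in $T^*M$ flexible?
\end{question}

The paper is organized as follows. Section \ref{sec:background} recalls Weinstein structures, families of Legendrians and tubes. Section \ref{sec:proofs} contains the proofs.

\section{Background}\label{sec:background}

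\subsection{Weinstein structures}

\subsubsection{Definitions}
A \emph{Weinstein structure} $(\lambda,\phi)$ consists of a $1$-form $\lambda$ such that $d\lambda$ is symplectic and an exhausting Morse function $\phi$. The Liouville field $Z$, defined by $i_Zd\lambda=\lambda$, must be complete and gradient-like for $\phi$; see \cite{CE}. We also call $\phi$ a Lyapunov function for $Z$. The \emph{skeleton} is the union of the stable manifolds of the critical points. Our functions have finitely many critical points, so a large sublevel set is a Weinstein domain.

Following \cite{EGL}, an exact Lagrangian $L$ is \emph{regular} if there is a Weinstein homotopy, during which $L$ stays Lagrangian, to a structure whose Liouville field is tangent to $L$. If $L$ is closed, the Weinstein domain can then be built from a disk bundle in $T^*L$ by attaching a Weinstein cobordism. The Lagrangian is \emph{flexible} if this cobordism can be chosen flexible. This holds in particular when all critical points of $\phi$ lie on $L$ and have the same index for $\phi$ as for $\phi|_L$, since the cobordism then has no critical points.

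A \emph{Weinstein hypersurface} in a contact manifold is a compact hypersurface on which some contact form restricts to a Liouville form, whose Liouville field points outward along the boundary and has a Lyapunov function \cite[Section 2]{El}. As in \cite{El}, we allow here the canonical Morse--Bott structure on a cotangent bundle. The thickening $\Sigma(\Lambda)$ is independent of choices up to isotopy through Weinstein hypersurfaces.

\subsubsection{Cotangent bundles and jet spaces}
From now on $\lambda=p\,dq$ is the canonical form on $T^*M$. Choose a metric and a Morse function $h$ on $M$. For small $\epsilon>0$, put
\[
\rho=\tfrac12|p|^2,\qquad k_0=\epsilon\, p(\nabla h),\qquad
\lambda_0=\lambda-dk_0,\qquad \phi=\rho+\epsilon h .
\]
The Liouville field $Z$ of $\lambda_0$ is the sum of the fiberwise radial field and the cotangent lift of $\epsilon\nabla h$. It is complete and tangent to $M$, and for small $\epsilon$ it satisfies
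\begin{equation}\label{eq:flow}
d\rho(Z)\ge\rho,\qquad dh(Z)=\epsilon|\nabla h|^2 .
\end{equation}
So $(\lambda_0,\phi)$ is a Weinstein structure with skeleton $M$, and we call it \emph{standard}. Letting $\epsilon$ decrease to zero connects it to the canonical structure.

On $J^1M=T^*M\times\R$ we use the contact form $\alpha=\lambda-dz$. A \emph{Legendrian lift} of an exact Lagrangian $L$ is the graph of a primitive of $\lambda|_L$. A positive function $a$ on $M$ defines a contactomorphism
\[
\mu_a(q,p,z)=(q,\ ap+z\,da,\ az),
\]
which fixes the zero section. The maps $\mu_{a^c}$, $c\in[0,1]$, join it to the identity.

\subsection{Families of Legendrians}\label{ssec:families}

A \emph{formal Legendrian embedding} is a smooth embedding $f$ together with a homotopy of bundle monomorphisms from $df$ to a monomorphism with Legendrian image. Formal Lagrangian embeddings are defined in the same way. A genuine embedding is regarded as a formal one with the constant homotopy.

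Let $B\subset\R^k$ be open. A family $f_b:V\to J^1V$, $b\in B$, of genuine or formal Legendrian embeddings is \emph{compactly supported} if it equals the inclusion of the zero section outside a compact subset of $B\times V$. It is \emph{formally trivial} if it is homotopic to the constant family through families of formal Legendrian embeddings supported in a common compact set.

The \emph{spin} of a genuine family is the Legendrian embedding
\begin{gather*}
B\times V\longrightarrow T^*B\times J^1V=J^1(B\times V),\\
(b,x)\longmapsto\big(b,\eta(b,x),f_b(x)\big),\qquad \eta_j=-\alpha(\partial f_b/\partial b_j);
\end{gather*}
compare \cite{SS}. The component $\eta$ is forced by the Legendrian condition. Hence the parameters can be spun all at once or in stages, with the same result.

A \emph{loop} is a compactly supported family $f_r$ with $r\in(0,1)$, extended to $r=0,1$ by the zero section. Fix a smooth function $\theta:\R\to[0,1]$ with $\theta(t)=0$ for $t\le2$ and $\theta(t)=1$ for $t\ge3$. Given a collar in $M$, we define $\Lambda(f)\subset J^1M$ to be the spin of $t\mapsto f_{\theta(t)}$ over the collar and the zero section elsewhere.

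\begin{lemma}\label{lem:spin}
Suppose that a compactly supported family of Legendrian embeddings is formally trivial. Then so is the family obtained by spinning some or all of its parameters.
\end{lemma}

\begin{proof}
Let $b$ denote the parameters to be spun. A formal family has a \emph{formal spin}, with underlying embedding $(b,x)\mapsto(b,0,f_b(x))$. Its differential is homotoped linearly to $\id\oplus df_b$, and then to a Legendrian monomorphism by the given homotopy of $df_b$. This construction is continuous in the family and preserves compact supports. So it suffices to join the spin of a genuine family to its formal spin in a canonical way.

For $c\in[0,1]$ consider the embedding $e_c(b,x)=(b,c\eta(b,x),f_b(x))$. The spin of the family $b\mapsto f_{b_0+c(b-b_0)}$ takes $(b_0,x)$ to $e_c(b_0,x)$. Let $A_c(b_0,x)$ be its differential at that point, which is a Legendrian monomorphism. The maps $de_c$ and $A_c$ agree on $TV$, where they are injective, and both induce the identity on $TB$. So the segment between them consists of monomorphisms. This defines a path of formal Legendrian embeddings from the formal spin at $c=0$ to the spin at $c=1$. It is constant outside the support of the family.
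\end{proof}

\subsection{Generating functions and tubes}

A smooth function $F(x,W)$ on $M\times\R^d$ \emph{generates} a Legendrian $\Lambda\subset J^1M$ if $0$ is a regular value of $\partial_WF$ and the map $(x,W)\mapsto(x,\partial_xF,F)$ is a diffeomorphism from $\{\partial_WF=0\}$ onto $\Lambda$. The critical points of $F(x,\cdot)$ then correspond to the points of $\Lambda$ over $x$. Such a critical point is nondegenerate exactly when $\Lambda\to M$ is a local diffeomorphism at the corresponding point.

We use the model of the tube space from \cite[Section 2]{OAI}. Consider the $C^1$ functions on $\R^{k+l}$ that are positively homogeneous of degree two and have no critical point except the origin. Give this set the $C^1$ topology on the unit sphere. Let $\T_{k,l}$ be the path component of the quadratic form $-|w'|^2+|w''|^2$ on $\R^k\times\R^l$, and call its elements \emph{tube functions}. A family of tube functions is \emph{smooth} if it is smooth away from the origin. Every homotopy class of families has a smooth representative. The stable tube space $\T$ is the homotopy colimit of the $\T_{k,l}$ under addition of positive and negative squares.

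The set of unit vectors on which a tube function is negative has the homotopy type of a sphere. This defines a map $\gamma:\T\to BG$ to the classifying space for stable spherical fibrations.

\begin{theorem}[Waldhausen \cite{Wa}, Waldhausen--Jahren--Rognes \cite{WJR}, Rognes \cite{Ro}]\label{thm:tubes}
The homotopy fiber of $\gamma$ is the stable smooth h-cobordism space $\mathcal H$ of a point. The $2$-primary part of $\pi_9\mathcal H$ is $\Z/8\oplus(\Z/2)^2$.
\end{theorem}

See \cite[Section 2]{OAI} for this formulation. We also use that $\pi_{10}BG$ is the stable stem $\pi_9^s\cong(\Z/2)^3$ \cite{To}. The obstruction that distinguishes our examples is the following.

\begin{theorem}[{\cite[Section 3]{OAI}}]\label{thm:one_critical}
Let $g_b$, $b\in S^9$, be a smooth family of tube functions on $\R^N$, and let $Q$ be a nondegenerate quadratic form on $\R^j$. Let $F_b$ be a smooth family of functions on $\R^N\times\R^j$ such that $F_b-g_b\oplus Q$ and its differential are uniformly bounded. Suppose that each $F_b$ has exactly one critical point and that this point is nondegenerate. If $\gamma\circ g:S^9\to BG$ is null-homotopic, then so is $g:S^9\to\T$.
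\end{theorem}

The main proposition of \cite[Section 3]{OAI} states this for families that are homogeneous outside a ball, with data at infinity in $\T_{p,p}$ for some $p\ge20$. The version above follows by adding squares to balance the indices and applying the smoothing lemma of the same section. That lemma makes the family homogeneous outside a ball without changing its critical points or its stable class.

\section{Proofs of Main Results}\label{sec:proofs}

We begin with Theorem \ref{thm:loops}, which does not involve tubes. The first step is to choose a good contact isotopy.

\begin{lemma}\label{lem:extension}
Let $f_r$ be a loop of Legendrian embeddings $V\to J^1V$. There is a compactly supported contact isotopy $\psi_r$ of $J^1V$ such that $\psi_0=\id$, $\psi_r|_V=f_r$, and $\psi_1$ is the identity near $V$.
\end{lemma}

\begin{proof}
The isotopy extension theorem gives $\psi_r$ with all the properties except the last. Let $\delta_c(q,p,z)=(q,cp,cz)$. Since $\psi_1$ fixes $V$ pointwise, the contactomorphisms $\delta_c^{-1}\psi_1\delta_c$, $c\in(0,1]$, extend smoothly to $c=0$. The limit covers the identity of $V$, is linear on the fibers, and multiplies $\alpha$ by a positive function $a$ on $V$. Hence it equals $\mu_a$.

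Joining $\mu_a$ to the identity, we obtain a contact isotopy from $\id$ to $\psi_1$. It fixes $V$ pointwise and is the identity over the complement of a compact subset of $V$. Cut off its Hamiltonian outside a neighborhood of $V$. This gives a compactly supported contact isotopy $\chi_r$ that fixes $V$ pointwise and satisfies $\chi_1=\psi_1$ near $V$. Now replace $\psi_r$ by $\psi_r\chi_r^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loops}]
Write $Y=J^1V$ and let $R$ be the Reeb field of $\alpha$ on $Y$. Let $\psi_r$ be as in Lemma \ref{lem:extension}, with contact vector field $X_r$ and Hamiltonian $H_r=\alpha(X_r)$. Choose a compact set $A\subset Y$ containing the supports of all the $H_r$. The support $A_1\subset A$ of $\psi_1$ is disjoint from $V$.

Let $t$ be the collar coordinate and $\tau$ its dual momentum. Choose the metric on $M$ to be a product on the collar, and choose the Morse function $h$ to equal $t$ there. Over the collar we then have $\lambda_0=\lambda-d(\epsilon\tau)$. We will first take $\epsilon$ small and then take a second constant $C$ large.

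\smallskip
\noindent\emph{Step 1: an embedded symplectization.}
On $\R\times Y$ we use both $t$ and $s=t/\epsilon-C$ as the first coordinate. For $-1<t<4$, define $\iota(t;q,p,z)\in T^*M$ to be the covector
\begin{equation}\label{eq:iota}
\epsilon^{-1}e^sz\,dt+e^sp\,dq \quad\text{at the point }(t,q).
\end{equation}
Then
\[
\iota^*\lambda_0=e^sz\,ds+e^sp\,dq-d(e^sz)=e^s\alpha,
\]
so $\iota$ takes $\partial_s$ to $Z$. Extend $\iota$ to all of $\R\times Y$ by the flow of $Z$. The extension still satisfies $\iota^*\lambda_0=e^s\alpha$.

By \eqref{eq:flow}, $h$ never decreases along $Z$. It increases strictly along $Z$ at points of $\iota(\{t=2\})$, where $h=2$. So every trajectory meets this hypersurface at most once, and $\iota$ is an open embedding. Since $M$ is invariant under the flow, $\iota^{-1}(M)=\R\times V$.

\smallskip
\noindent\emph{Step 2: the symplectomorphism.}
Let $\widehat\psi_r$ be the lift of $\psi_r$ that preserves $e^s\alpha$. It is generated by $\widehat X_r=X_r-dH_r(R)\partial_s$. Choose a smooth function $\beta:\R\to[0,1]$ with $\beta(t)=0$ for $t\le0$ and $\beta(t)=1$ for $t\ge1$. Let $\Psi_r$ be the Hamiltonian isotopy of $\R\times Y$ generated by $\beta(t)e^sH_r$. Its vector field is
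\begin{equation}\label{eq:field}
E_r=\beta(t)\widehat X_r+\epsilon\beta'(t)H_rR .
\end{equation}
This field is bounded and supported in $\{t\ge0\}\times A$, so it is complete. Take $\epsilon$ so small that $\epsilon|dH_r(R)|<1/4$ everywhere. Then $\Psi_r$ changes $t$ by less than $1/4$, and so $\Psi_r=\widehat\psi_r$ on $\{t\ge5/4\}$. Cartan's formula gives $\mathcal L_{E_r}(e^s\alpha)=d(\epsilon\beta'e^sH_r)$. Therefore
\begin{equation}\label{eq:primitive}
\Psi_r^*(e^s\alpha)=e^s\alpha+d\kappa_r,\qquad
\kappa_r=\int_0^r\Psi_u^*(\epsilon\beta'e^sH_u)\,du,
\end{equation}
and $\kappa_r$ is supported in $\{0\le t\le5/4\}\times A$.

The support of $\Psi_1$ lies in
\[
\big(\{0\le t\le5/4\}\times A\big)\ \cup\ \big(\{t\ge0\}\times A_1\big).
\]
The first set is compact. On the second, $\rho\circ\iota$ tends uniformly to infinity with $t$, by \eqref{eq:flow} and because the compact set $A_1$ misses $V$. So the image of the union under $\iota$ is closed in $T^*M$. Hence $\iota\Psi_1\iota^{-1}$ extends by the identity to a symplectomorphism $\Phi$ of $T^*M$. By \eqref{eq:primitive}, we have $\Phi_*\lambda_0=\lambda_0-dk$, where $k=\kappa_1\circ\Psi_1^{-1}\circ\iota^{-1}$ is supported in the compact set
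\[
K=\iota\big(\{0\le t\le3/2\}\times A\big).
\]
The map $\Psi_1$ fixes the points of $\R\times V$ with $t\le0$ or $t\ge5/4$. So $L=\Phi(M)$ agrees with $M$ outside $K$.

\smallskip
\noindent\emph{Step 3: the Weinstein homotopy.}
We measure vectors on $\R\times A$ with the sum of $ds^2$ and a fixed metric on $Y$. By \eqref{eq:field}, the fields $E_r$ and their first derivatives are bounded independently of $\epsilon\le1$ and $C$. Hence so are the differentials of $\Psi_r$ and $\Psi_r^{-1}$. Moreover,
\[
[\partial_s,E_r]=\epsilon\beta'\widehat X_r+\epsilon^2\beta''H_rR=O(\epsilon).
\]
Integrating the identity $\frac{d}{dr}\Psi_r^*\partial_s=\Psi_r^*[E_r,\partial_s]$ gives $\Psi_1^*\partial_s=\partial_s+O(\epsilon)$, and therefore $(\Psi_1)_*\partial_s=\partial_s+O(\epsilon)$. Fix $\epsilon$ so that the last error has norm at most $1/2$.

The Liouville field of $\lambda_0-r\,dk$ is $Z_r=(1-r)Z+r\Phi_*Z$. It equals $Z$ outside $K$. On $K$ it has norm at most $3/2$ and satisfies $ds(Z_r)\ge1/2$. Since $h=t$ on $K$, we get
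\[
d(\epsilon h)(Z_r)=\epsilon^2ds(Z_r)\ge\epsilon^2/2 .
\]
On the other hand, $\rho=\frac12e^{2s}(\epsilon^{-2}z^2+|p|^2)$ in the coordinates \eqref{eq:iota}, and $s\le 2/\epsilon-C$ on $K$. So for large $C$ we have $|d\rho(Z_r)|<\epsilon^2/4$ on $K$, and thus $d\phi(Z_r)>0$ there. This proves that $(\lambda_0-r\,dk,\phi)$ is a Weinstein homotopy.

The field $Z_1=\Phi_*Z$ is tangent to $L$ and has skeleton $L$. The symplectic form is constant during the homotopy, so $L$ is regular. The critical points of $\phi$ lie on $M\setminus K$, near which $L=M$. They have the same index for $\phi$ as for $\phi|_L$, so $L$ is flexible.

\smallskip
\noindent\emph{Step 4: the Legendrian class.}
We construct an isotopy $\Gamma_r$ of closed Legendrians in $J^1M$ from two pieces.

Over the part $\{t\le2\}$ of the collar, take the embedded Lagrangian $\iota\Psi_r(\R\times V)$. We have $\lambda=\lambda_0+d(\epsilon\tau)$, and $e^s\alpha$ vanishes on $\R\times V$. By \eqref{eq:primitive}, we can therefore lift this Lagrangian using the primitive $\epsilon\tau+\kappa_r\circ\Psi_r^{-1}\circ\iota^{-1}$. For $3/2\le t\le2$ the Lagrangian is $\iota(\R\times f_r(V))$ and the primitive is $\epsilon\tau=e^sz$.

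Over the part $\{t\ge3/2\}$ of the collar, take the image under $\mu_{e^s}$ of the spin of the path
\begin{equation}\label{eq:path}
t\longmapsto f_{r+(1-r)\theta(t)} .
\end{equation}
This is an embedded Legendrian. For $t\le2$ the path is constant. Comparing the formula for $\mu_{e^s}$ with \eqref{eq:iota} shows that the two pieces agree for $3/2\le t\le2$.

Their union is the zero section for $t\le0$, for $t\ge3$, and over the complement of a compact subset of $V$. Extending it by the zero section gives $\Gamma_r$. By construction, $\Gamma_1$ is a Legendrian lift of $L$. Also $\Gamma_0=\mu_a(\Lambda(f))$, where $a$ is any positive function on $M$ equal to $e^s$ on the collar. Hence the lift of $L$ is Legendrian isotopic to $\Lambda(f)$.

\smallskip
\noindent\emph{Step 5: the formal class.}
A path $j_t:V\to Y$ of formal Legendrian embeddings has a \emph{trace} $(t,x)\mapsto(t,j_t(x))$ in $\R\times Y$. We make the trace a formal Lagrangian embedding by homotoping its differential linearly to $\id\oplus dj_t$ and then applying the given homotopy of $dj_t$. Where the path is constant and genuine, the trace is a genuine Lagrangian cylinder.

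Now repeat Step 4 in $T^*M$, with the second piece replaced by the image under $\iota$ of the trace of \eqref{eq:path}. This gives a formal Lagrangian isotopy from $L$ to the trace of $t\mapsto f_{\theta(t)}$, extended by the zero section. If $f$ is formally trivial, the traces of a null-homotopy continue this isotopy to the zero section.
\end{proof}

Next we show that the behavior of a generating function at infinity persists under Legendrian isotopy. Let $g_x$, $x\in M$, be a smooth family of tube functions on $\R^N$. We say that a smooth function $F$ on $M\times\R^N\times\R^j$ is \emph{asymptotic to $g$} if, for some nondegenerate quadratic form $Q$ on $\R^j$, the difference $F-g\oplus Q$ and all its first derivatives are bounded. Writing $W$ for the fiber variable, we then have constants $c_1,c_2>0$ such that
\begin{equation}\label{eq:growth}
|\partial_WF|\ge c_1|W|-c_2,\qquad |\partial_xF|\le c_2(1+|W|^2).
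\end{equation}

\begin{proposition}\label{prop:transport}
If a closed Legendrian $\Lambda\subset J^1M$ has a generating function asymptotic to $g$, then so does every Legendrian that is Legendrian isotopic to $\Lambda$.
\end{proposition}

\begin{proof}
We extend the isotopy to a compactly supported contact isotopy, apply the fragmentation lemma \cite{Ba}, and subdivide in time. It then suffices to treat $\psi(\Lambda)$, where $\psi$ is a contactomorphism supported in a fixed compact subset of $J^1\R^n$ for a chart $\R^n\subset M$, and is as $C^1$-close to the identity as we like. Let $B\subset\R^n$ be a compact set over which $\psi$ is supported.

Write $\psi(q,p,z)=(\bar q,\bar p,\bar z)$ and $\psi^*\alpha=a\alpha$, and put $u=z+p\cdot(\bar q-q)$. The map $\Xi(q,p,z)=(\bar q,p,u)$ is a compactly supported diffeomorphism that is $C^1$-close to the identity. So $\bar z=u+S(\bar q,p,u)$ for a function $S$ with compact support over $B$. From
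\[
\bar p\,d\bar q-d\bar z=a(p\,dq-dz)=a\big(p\,d\bar q+(\bar q-q)\,dp-du\big)
\]
we read off
\begin{equation}\label{eq:S}
1+S_u=a,\qquad S_p=a(q-\bar q),\qquad S_{\bar q}=\bar p-ap .
\end{equation}

Let $F$ be the given generating function. We introduce new fiber variables $\xi,\eta\in\R^n$ and a cutoff $\nu=\nu_1(\bar q)\nu_2(\xi)\nu_3(W)$. Each factor is compactly supported with values in $[0,1]$, and $\nu_1=1$ near $B$. Set
\[
U=F(\bar q+\nu\xi,W)-\eta\cdot\xi,\qquad F'=U+\nu\,S(\bar q,\eta,U).
\]
The difference $F'-(F-\eta\cdot\xi)$ is a sum of two terms. The term $F(\bar q+\nu\xi,W)-F(\bar q,W)$ is independent of $\eta$ and compactly supported in the other variables. The term $\nu S$ is compactly supported. So $F'$ extends over $M$ by $F-\eta\cdot\xi$ and is asymptotic to $g$.

It remains to choose $\nu_2$ and $\nu_3$ so that $F'$ generates $\psi(\Lambda)$. The function $a'=1+\nu S_u$ is bounded below by $a_0=\min(1,\min a)>0$, and
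\begin{align*}
\partial_\eta F'&=-a'\xi+\nu S_p,\\
\partial_WF'&=a'\big(\partial_WF+(\partial_qF\cdot\xi)\,\partial_W\nu\big)+S\,\partial_W\nu .
\end{align*}
By the first formula, every fiberwise critical point lies in the ball $|\xi|\le\max|S_p|/a_0$. Choose $\nu_2=1$ near this ball. Then choose $\nu_3$ equal to $1$ near $\{|W|\le R_0\}$, with $|d\nu_3|\le\delta/|W|$. By \eqref{eq:growth} and the second formula, $\partial_WF'\ne0$ for $|W|\ge R_0$, provided that $\delta$ is small and $R_0$ is large. Thus $\nu=\nu_1(\bar q)$ near every fiberwise critical point.

Over the complement of $B$ we have $S=0$. The critical equations are then $\xi=0$, $\partial_WF=0$ and $\eta=\nu_1\partial_qF$. They are regular, and $F'$ generates $\Lambda$, which agrees with $\psi(\Lambda)$ there.

Over a neighborhood of $B$ we have $\nu=1$ near the critical points. Put $q=\bar q+\xi$ and $z=F(q,W)$. The equations for $W$ and $\xi$ are
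\[
\partial_WF(q,W)=0,\qquad \eta=\partial_qF(q,W).
\]
They are regular, and their solutions are parametrized by a point $(q,\eta,z)\in\Lambda$ and a free variable $\bar q$. By \eqref{eq:S}, the equation for $\eta$ says that the first component of
\[
\Xi^{-1}\big(\bar q,\ \eta,\ z+\eta\cdot(\bar q-q)\big)
\]
equals $q$. This equation is regular in $\bar q$, because $\Xi$ is $C^1$-close to the identity and $\eta$ is bounded on its support. It holds exactly when $\bar q$ is the base point of $\psi(q,\eta,z)$. At such a point $F'=\bar z$ and $\partial_{\bar q}F'=a\eta+S_{\bar q}=\bar p$. So $F'$ generates $\psi(\Lambda)$.
\end{proof}

We now choose the family of tubes. Compared with \cite{OAI}, we need one more property, namely that the gradients are homotopically trivial.

\begin{lemma}\label{lem:class}
For every sufficiently large $N$ there are $k,l$ with $k+l=N$ and a class $[g]\in\pi_9\T_{k,l}$ with the following properties. Its image in $\pi_9\T$ is non-zero and lies in the kernel of $\gamma_*$. Its image under the map
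\[
\T_{k,l}\longrightarrow\mathrm{Map}(S^{N-1},\R^N\setminus0),\qquad g\longmapsto\nabla g|_{S^{N-1}},
\]
is zero.
\end{lemma}

\begin{proof}
Theorem \ref{thm:tubes} gives an exact sequence
\[
\pi_{10}BG\longrightarrow\pi_9\mathcal H\longrightarrow\pi_9\T\xrightarrow{\ \gamma_*\ }\pi_9BG
\]
and an element $e\in\pi_9\mathcal H$ of order $8$. The group $\pi_{10}BG$ has exponent $2$, so the element $2e$ of order $4$ is not in its image. Hence $2e$ maps to a non-zero element of $\ker\gamma_*$.

For all large $k$ and $l$, the image of $e$ in $\pi_9\T$ comes from a class $e'\in\pi_9\T_{k,l}$. Put $[g]=2e'$. For $N\ge12$, the ninth homotopy group of the mapping space is $\pi_9^s$, which has exponent $2$. So the gradient map sends $2e'$ to zero.
\end{proof}

Fix such an $N$ and write $S=S^{N-1}$. Let $g_0(w)=\langle Jw,w\rangle$ be the base point of $\T_{k,l}$, where $J$ is diagonal with entries $\pm1$. Let $B^8$ be the open unit ball. We represent $[g]$ by a smooth family $g_b$, $b\in(0,1)\times B^8$, that equals $g_0$ outside a compact set.

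To turn this family into Legendrians, consider the diffeomorphism $P:S\times\R^N\to J^1S$ given by
\[
P(v,w)=\Big(v,\ -\langle w,\cdot\rangle|_{T_vS}+\tfrac14d(g_0|_S),\ -\tfrac12\langle v,w\rangle+\tfrac14g_0(v)\Big).
\]
We have $P^*\alpha=\frac12(\langle v,dw\rangle-\langle w,dv\rangle)$. So $P$ identifies $J^1S$ with the open set $\{v\ne0\}$ in the standard contact sphere, viewed as the space of rays $[v:w]$ in $\R^N\times\R^N$. The graph of $\nabla g_b$ is a Lagrangian cone. We define
\[
f_b:S\longrightarrow J^1S,\qquad f_b(Ju)=[\nabla g_b(u):u].
\]
This is a Legendrian embedding, since $u$ can be recovered from the ray. If $g_b=g_0$, then $f_b(v)=P(v,Jv/2)=(v,0,0)$. Thus $f_b$ is a compactly supported family.

\begin{lemma}\label{lem:formal}
The family $f_b$ is formally trivial.
\end{lemma}

\begin{proof}
Exchanging the roles of $v$ and $w$ identifies the open set $\{w\ne0\}$ with another copy of $J^1S$, whose projection to $S$ is $[v:w]\mapsto w/|w|$. Every smooth map $\sigma:S\to\R^N$ defines a section $u\mapsto[\sigma(u):u]$ of this projection. If $\sigma$ is nowhere zero, the section lies in $\{v\ne0\}$.

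At each point of a $1$-jet space, the right inverses of the differential of the projection that have Legendrian image form a non-empty affine space. The segment joining such a right inverse to the differential of a section consists of right inverses, and hence of monomorphisms. So every family of sections can be made into a family of formal Legendrian embeddings. This can be done relative to a subfamily that is already Legendrian.

By Lemma \ref{lem:class}, the family $\nabla g_b|_S$ is homotopic to the constant family $\nabla g_0|_S$ through nowhere-zero maps, with compact support in $b$. Applying the previous paragraph to this homotopy proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $n_0$ so that Lemma \ref{lem:class} applies to $N=n-8$ whenever $n\ge n_0$, and put $V=B^8\times S$. Spinning the last eight parameters of $f_b$ gives a loop $\hat f$ of Legendrian embeddings $V\to J^1V$. It is formally trivial by Lemmas \ref{lem:spin} and \ref{lem:formal}.

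Embed $[-1,4]\times\overline{B^8}$ in $S^9$ and fix a point $v_0\in S$. The $i$th summand $S^9\times S$ of $M$ then contains a collar $C_i=[-1,4]\times\overline V$ and a sphere $S_i=S^9\times\{v_0\}$. We form the connected sums away from these sets. Let $L_i$ be the Lagrangian that Theorem \ref{thm:loops} associates to $C_i$ and $\hat f$. It satisfies (1) and (2), and its Legendrian lift is isotopic to the Legendrian $\Lambda(\hat f)$ built over $C_i$. For $L_0$ we take $\Phi=\id$.

To prove (3), fix $i\ge1$. We first write down a generating function for $\Lambda(\hat f)$, following \cite{OAI}. Define a family of tube functions on $M$ by $g_x=g_{(\theta(t),b')}$ for $x=(t,b',v)\in C_i$, and by $g_x=g_0$ elsewhere. Extend the projection $C_i\to S$ to a smooth map $v:M\to\R^N$. Let $\chi$ be a smooth function equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. For small $\delta>0$, put
\begin{align*}
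G_x(w)&=g_0(w)+\chi(|w|/\delta)\big(g_x(w)-g_0(w)\big),\\
F(x,w)&=G_x(w)-\langle v(x),w\rangle+\tfrac14g_0(v(x)).
\end{align*}
These functions are smooth. Away from the support of the family we have $F=g_0(w-Jv(x)/2)$, which generates the zero section.

Over $C_i$ we have $|v|=1$. For $|w|\le\delta$, both $|\nabla G_x|$ and $|\nabla g_x|$ are $O(\delta)$, and hence less than $1$. So the critical equation is $\nabla g_x(w)=v$. It is regular: varying $v$ gives all the directions in $v^\perp$, and varying $w$ radially gives the direction $v$. At a solution, Euler's identity gives $g_x(w)=\frac12\langle v,w\rangle$. Therefore, for fixed $(t,b')$, the solution generates the point $P(v,w)\in J^1S$. These points make up $f_{(\theta(t),b')}(S)$. It follows that $F$ generates the spin of this family, which is $\Lambda(\hat f)$.

Now multiply the term $\langle v(x),w\rangle$ by $1-\chi(|w|/R_0)$. The gradient of the product in $w$ is bounded independently of $R_0$, while $|\nabla g_x|$ grows linearly. So for large $R_0$ this creates no fiberwise critical points and changes nothing near the existing ones. The resulting generating function is asymptotic to $g$.

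Suppose that the Legendrian lifts of $L_i$ and $L_j$ are isotopic for some $j\ne i$, where $j=0$ is allowed. By Proposition \ref{prop:transport}, the lift of $L_j$ has a generating function $F'$ asymptotic to $g$. Over a neighborhood of $S_i$, the Lagrangian $L_j$ is the zero section. Hence for each $x\in S_i$ the function $F'(x,\cdot)$ has exactly one critical point, and this point is nondegenerate.

For a suitable orientation of $S_i$, the family $g|_{S_i}$ represents the class of Lemma \ref{lem:class}. Its image under $\gamma$ is therefore null-homotopic, and Theorem \ref{thm:one_critical} shows that $g|_{S_i}$ is null-homotopic in $\T$. This contradicts Lemma \ref{lem:class}. Finally, a Hamiltonian isotopy of closed exact Lagrangians lifts to a Legendrian isotopy, so $L_i$ and $L_j$ are not Hamiltonian isotopic either.
\end{proof}

We finish by realizing the Weinstein homotopy as an isotopy of hypersurfaces in $J^1M$.

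\begin{proof}[Proof of Theorem \ref{thm:thickening}]
The Legendrians are pairwise non-isotopic by Theorem \ref{thm:main}(3). For $i\ge1$, the Legendrian $\Lambda_i$ is isotopic to $\Lambda(\hat f)$, which is formally isotopic to the zero section by Lemma \ref{lem:spin}. It remains to join $\Sigma(\Lambda_i)$ to the thickening $\Sigma(M)$ of the zero section.

For a function $\ell$ on $T^*M$ and a compact domain $D\subset T^*M$, let $\Sigma(\ell,D)\subset J^1M$ be the graph of $\ell$ over $D$. The contact form restricts to $\lambda-d\ell$ on this graph. Let $\lambda_0=\lambda-dk_0$, $\Phi$ and $k$ be as in Theorem \ref{thm:main}(1), and define
\[
\widetilde\Phi(x,z)=\big(\Phi(x),\ z-k_0(x)+(k_0+k)(\Phi(x))\big),\qquad x\in T^*M .
\]
Since $\lambda-d(k_0+k)=\Phi_*\lambda_0$, we have
\[
\widetilde\Phi^*\alpha=\lambda_0+dk_0-dz=\alpha .
\]
The map $\widetilde\Phi$ takes the zero section to a Legendrian lift of $L_i$. Any two lifts differ by a translation in $z$, so we may assume that this lift is $\Lambda_i$. Then $\widetilde\Phi(\Sigma(M))$ is a thickening of $\Lambda_i$.

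Let $D=\{\rho\le c\}$ contain the support of $k$ in its interior. Consider the following isotopies.
\begin{enumerate}
\item Enlarge the disk bundle $\Sigma(M)$ to $\Sigma(0,D)$, and then follow $\Sigma(rk_0,D)$ for $r\in[0,1]$. The induced structures are canonical or standard.
\item Follow $\Sigma(k_0+rk,D)$ for $r\in[0,1]$. The induced forms are $\lambda_0-r\,dk$. They have Lyapunov function $\phi$ and equal $\lambda_0$ near $\partial D$.
\item Move $\Sigma(k_0+k,D)$ to $\Sigma(k_0+k,\Phi(D))$ by sliding the boundary along the Liouville field $\Phi_*Z$. This is possible because $\partial D$ and $\partial\Phi(D)$ both meet every trajectory outside the skeleton transversely and exactly once.
\item Since $\Sigma(k_0+k,\Phi(D))=\widetilde\Phi(\Sigma(k_0,D))$, we can apply $\widetilde\Phi$ to the reverse of the first isotopy.
\end{enumerate}
Each of these is an isotopy through Weinstein hypersurfaces. Their concatenation starts at $\Sigma(M)$ and ends at $\widetilde\Phi(\Sigma(M))=\Sigma(\Lambda_i)$.
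\end{proof}

\end{document}
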